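\documentclass[reqno,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\title{Uniform estimates for minimal hypersurfaces of bounded index\\ in degenerating ambient metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Nk}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dist}{dist}
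\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\An}{An}

\begin{document}
\maketitle

\begin{abstract}
We prove estimates for closed embedded minimal hypersurfaces in terms of their Morse index which remain uniform when the ambient metric degenerates. If $N^{n+1}$, $3\le n\le 6$, has $n\le\Ric\le K$ and volume at least $v$, the area of such a hypersurface is at most $C(n,K,v)(1+\ind)^{1/(n-1)}$. No bound on the sectional curvature is assumed. In an Einstein four-manifold with $\Ric=3g$, two-sided hypersurfaces satisfy $\mathrm{Area}^2\le C\Vol(N)(\chi(N)+\ind)$ with an absolute constant $C$. We also prove that total curvature is quantised along non-collapsed degenerations of Einstein four-manifolds. As a corollary, the two-sided embedded minimal hypersurfaces of index at most $I$ in all four-manifolds with $\Ric=3g$ and volume at least $v$ have only finitely many diffeomorphism types.
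\end{abstract}

%------------------------------------------------------------------
\section{Introduction and main results}

Let $(N^{n+1},g)$ be a closed connected Riemannian manifold, and let $\mathfrak{M}(N)$ be the class of its closed, smooth, embedded minimal hypersurfaces. Variational constructions produce elements of $\mathfrak{M}(N)$ with a bound on their Morse index, and one would like to know how much geometry this single number controls.

For a fixed metric, and in the presence of an area bound, the answer is well understood when $2\le n\le6$. Sharp \cite{Sha17} proved a compactness theorem. Chodosh--Ketover--Maximo \cite{CKM17} and Buzano--Sharp \cite{BS18} showed that only finitely many diffeomorphism types occur, and the latter authors proved that the total curvature is bounded and quantised. Song \cite{Son23} bounded the Betti numbers linearly in the index.

Buzano and Sharp expected the area bound to be superfluous under a positive curvature assumption. For surfaces this is known \cite{CKM17,Can26}. In higher dimensions the question is related to the non-existence of complete stable hypersurfaces, which Chodosh--Li--Stryker \cite{CLS22} and Catino--Mastrolia--Roncoroni \cite{CMR24} established under assumptions on the sectional curvature. The theory of surfaces has a further feature: the area bound in terms of the genus, due to Choi--Wang \cite{CW83} and Yang--Yau \cite{YY80}, involves the ambient curvature only through a lower bound for $\Ric$. By contrast, the constants in \cite{Sha17,CKM17,BS18,Son23} depend on the full curvature tensor and on the injectivity radius, and they degenerate with the metric.

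The aim of this article is to obtain estimates in higher dimensions that are \emph{uniform over non-compact families of ambient metrics}, along which the curvature may blow up. As usual, $\ind(M)$ is the index of the quadratic form
\[
Q(V,V)=\int_M\big(|\nabla^\perp V|^2-|A|^2|V|^2-\Ric(V,V)\big)
\]
on sections of the normal bundle, where $A$ is the second fundamental form. The total curvature is $\A(M)=\int_M|A|^n$, and area means the Hausdorff measure $\h^n$. Our first result is the following.

\begin{theorem}\label{thm:ricci}
Let $3\le n\le6$, $K\ge n$ and $v>0$. There is $C=C(n,K,v)$ such that, if $ng\le\Ric\le Kg$ and $\Vol(N)\ge v$, then every $M\in\mathfrak{M}(N)$ satisfies
\[
\h^n(M)\le C\,\big(1+\ind(M)\big)^{\frac1{n-1}}.
\]
\end{theorem}

For Einstein four-manifolds no volume bound is needed, and the dependence on $N$ is explicit.

\begin{theorem}\label{thm:euler}
There is an absolute constant $C$ such that, if $N^4$ satisfies $\Ric=3g$, then every two-sided $M\in\mathfrak{M}(N)$ satisfies
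\[
\h^3(M)^2\le C\,\Vol(N)\,\big(\chi(N)+\ind(M)\big).
\]
\end{theorem}

We next extend the quantisation theorem of \cite{BS18} to Einstein four-manifolds which themselves bubble. The hypersurfaces may now concentrate inside ambient ALE bubbles, or at any scale in the regions joining these bubbles.

\begin{theorem}\label{thm:bubbles}
Let $(N_k,g_k)$ be closed Einstein four-manifolds with Einstein constants in $[-3,3]$, $\Vol(N_k)\ge v>0$ and $\diam(N_k)\le D$. Let $M_k\in\mathfrak{M}(N_k)$ be two-sided, with $\ind(M_k)\le I$ and $\h^3(M_k)\le\Lambda$. After passing to a subsequence, there are finitely many Einstein orbifolds $X_0,\dots,X_J$, where $X_0$ is the limit of $N_k$ and the others are Ricci-flat (possibly flat) blow-up limits, and finite sets $\Y_j\subset X_j$, with the following properties.
\begin{enumerate}
\item The corresponding rescalings of $M_k$ converge smoothly, with finite multiplicity, to properly embedded minimal hypersurfaces $\Sigma_j\subset X_j\setminus\Y_j$, which may be empty or disconnected.
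\item Counting each component of $\Sigma_j$ with its multiplicity,
\[
\lim_{k\to\infty}\A(M_k)=\sum_{j=0}^J\A(\Sigma_j)<\infty .
\]
\item The $M_k$ are all diffeomorphic to one another.
\item The closure of $\Sigma_j$ contains no orbifold point whose group has order greater than two.
\end{enumerate}
\end{theorem}

When the Einstein constant is positive, Theorem \ref{thm:ricci} removes the area hypothesis.

\begin{cor}\label{cor:finite}
Given $v>0$ and $I\in\mathbb N$, consider all two-sided $M\in\mathfrak{M}(N)$ with $\ind(M)\le I$, in all four-manifolds $N$ with $\Ric=3g$ and $\Vol(N)\ge v$. These hypersurfaces satisfy $\h^3(M)+\A(M)\le C(v,I)$, and they have only finitely many diffeomorphism types.

Moreover, suppose that a sequence $N_k$ of such manifolds converges to an orbifold, and that two-sided $M_k\in\mathfrak{M}(N_k)$ contain points converging to an orbifold point of order at least three. Then $\ind(M_k)\to\infty$.
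\end{cor}

\begin{remark}
The volume of a normalised K\"ahler--Einstein Fano manifold is bounded below, because its anticanonical degree is a positive integer. Hence Theorem \ref{thm:ricci} holds with one constant for all such manifolds of complex dimension two or three. Degenerations with orbifold points of order three already occur for cubic surfaces, see \cite{OSS16}.

We do not know whether the exponent $\frac1{n-1}$ is optimal. We have also not been able to remove the upper Ricci bound from Theorem \ref{thm:ricci}, or to prove an analogue of Theorem \ref{thm:bubbles} in higher dimensions.
\end{remark}

The area estimates come from integrating the Laplacian of the logarithm of the distance between neighbouring sheets of $M$. Frankel's second variation argument \cite{Fra66} gives this Laplacian a definite negative term. The errors are controlled by integrals over $N$, independently of the number of sheets, and these integrals converge because the ambient singularities have codimension four. In particular no monotonicity formula is used. The logarithm of the separation between sheets is familiar from the work of Colding--Minicozzi \cite{CM04}, and we count the index by means of a stability radius, as in \cite{Son23}. The bubbling argument follows the schemes of \cite{BS18} and Bando \cite{Ban90}; its main additional step is an area ratio bound across the ambient bubbles. An analogous quantisation for Yang--Mills connections is due to Chen--Zhu \cite{CZ25}.

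%------------------------------------------------------------------
\section{Local theory}\label{sec:local}

In this section $3\le n\le6$, $\Ric\ge-ng$ and $M\in\mathfrak{M}(N)$. Here and in Section \ref{sec:area}, constants $c,C$ depend only on $n$. We write $B_r(p)$ for geodesic balls and $\B_r\subset\R^{n+1}$ for Euclidean balls about the origin.

\begin{defn}\label{def:chart}
A \emph{chart of radius $r$ at $p$} is a local diffeomorphism $\Phi:\B_r\to N$ with $\Phi(0)=p$ such that $h=\Phi^*g$ satisfies
\[
\sup|h-\delta|+r\sup|\partial h|+r^{3/2}[\partial h]_{C^{1/2}}\le\tfrac1{100}.
\]
A $1$-Lipschitz function $\varrho:N\to(0,1]$ is \emph{admissible} if there is a chart of radius $\varrho(p)$ at every $p$. If $M$ is not two-sided, we require these charts to be injective.
\end{defn}

Non-injective charts allow us to treat collapsed regions. Note that the definition gives no pointwise control of the curvature.

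We use the stable Bernstein theorem. It is due to Chodosh--Li \cite{CL24} for $n=3$, Chodosh--Li--Minter--Stryker \cite{CLMS24} for $n=4$, Mazet \cite{Maz24} for $n=5$, and to the recent preprint of Hong--Li--Wang \cite{HLW26} for $n=6$.

\begin{prop}\label{prop:bernstein}
For $3\le n\le6$, every complete, connected, two-sided, stable minimal immersion of an $n$-manifold into $\R^{n+1}$ is flat.
\end{prop}

Fix an admissible function $\varrho$, and put
\begin{equation}\label{eq:s}
s_M(p)=\sup\{r>0\mid M\cap B_r(p)\text{ is stable}\},\qquad s=\min\{\varrho,\tfrac12 s_M\}.
\end{equation}
The function $s$ is positive and $1$-Lipschitz. Let $\Phi_p$ be the restriction to $\B_{s(p)}$ of the chart at $p$, and let $\tilde M_p=\Phi_p^{-1}(M)$. This is a properly embedded $h$-minimal hypersurface of $\B_{s(p)}$.

\begin{lemma}\label{lem:curv}
We have $|A|\le C/s(p)$ on $\tilde M_p\cap\B_{s(p)/2}$.
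\end{lemma}

\begin{proof}
Being properly embedded in a ball, $\tilde M_p$ is two-sided. It is also stable. This is clear if $\Phi_p$ is injective. Otherwise $M$ is two-sided, stability is equivalent to the existence of a positive Jacobi function \cite{FCS80}, and such a function pulls back.

If the estimate failed along a sequence, the usual point selection would give rescalings with $|A|=1$ at a base point and $|A|\le2$ on balls about it whose radii tend to infinity. The rescaled metrics subconverge in $C^{1,1/2}_{loc}$ to a flat metric, and their lower Ricci bounds tend to zero. Schauder estimates bound the local graphs in $C^{2,1/2}$. The limit is a complete, two-sided, stable minimal immersion with $|A|=1$ at the base point, contradicting Proposition \ref{prop:bernstein}.
\end{proof}

For $x\in M$, let $d(x)\in(0,\infty]$ be the infimum of the lengths of non-constant geodesics which start on $M$, orthogonally to $M$, and end at $x$. When it is small, this is the distance to the next sheet.

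\begin{lemma}\label{lem:sheets}
There are $c>0$ and $0<\eta<c/1000$, depending only on $n$, such that the following holds for every $p$, with $s=s(p)$, after a rotation of $\R^{n+1}$.
\begin{enumerate}
\item[(a)] The set $\tilde M_p\cap\B_{100\eta s}$ is covered by the graphs of finitely many functions $u_1<\dots<u_m$ over the disc of radius $cs$ in $\R^n$. These graphs lie in $\tilde M_p$, and $|Du_i|\le\frac1{100}$, $|D^2u_i|\le C/s$.
\item[(b)] Let $\xi\in\B_{20\eta s}$ lie on one of the graphs, and let $\tilde d(\xi)$ be its $h$-distance from the other graphs. Then $\min\{d(\Phi_p(\xi)),20\eta s\}=\min\{\tilde d(\xi),20\eta s\}$.
\item[(c)] If $\tilde d(\xi)<20\eta s$, any geodesic realising $\tilde d(\xi)$ meets $\tilde M_p$ only at its end points. The sine $\theta$ of its angle with the normal at $\xi$ satisfies $\theta^2\le C\tilde d(\xi)/s\le\frac14$.
\end{enumerate}
\end{lemma}

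\begin{proof}
By Lemma \ref{lem:curv} and Definition \ref{def:chart}, the Euclidean second fundamental form is at most $C/s$ in $\B_{s/2}$. So each point of $\tilde M_p\cap\B_{s/4}$ is the centre of a graphical piece of radius comparable to $s$, with second derivatives at most $C/s$. Two pieces centred in $\B_{100\eta s}$ cannot cross, so their central tangent planes make an angle at most $C\sqrt\eta$. This gives (a), on choosing first $c$ and then $\eta$ small.

An $h$-geodesic has Euclidean curvature at most $C/s$. If it leaves a graph orthogonally, it therefore stays nearly vertical for a length $20\eta s$, and meets each graph at most once. Hence a geodesic of length less than $20\eta s$ in the definition of $d(\Phi_p(\xi))$ lifts to one that starts on another graph. Conversely, a shortest path from $\xi$ to the other graphs meets them orthogonally. This proves (b) and the first assertion of (c).

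For $i<j$, the function $u_j-u_i$ is positive and has second derivatives at most $C/s$. Hence $|D(u_j-u_i)|^2\le C(u_j-u_i)/s$ on the disc of radius $cs/2$. Along the geodesic in (c), its direction, the metric and the gradients $Du_j$ change by at most $C\tilde d(\xi)/s$. The bound for $\theta$ follows.
\end{proof}

We also need a semiconcave version of $s$.

\begin{lemma}\label{lem:sigma}
There is a function $\sigma$ on $N$ with $s/2\le\sigma\le2s$ which is locally the minimum of finitely many smooth positive functions with Hessians bounded by $C/s$.
\end{lemma}

\begin{proof}
Choose a finite set $P\subset N$ such that the balls $B_{s(p)/100}(p)$, $p\in P$, cover $N$, and put
\[
\sigma(x)=\min\big\{s(p)+100|\xi|^2/s(p)\ \big|\ p\in P,\ |\xi|\le s(p)/2,\ \Phi_p(\xi)=x\big\}.
\]
The covering property gives $\sigma\le2s$. A competitor with $|\xi|=\lambda s(p)$ has $s(x)\le(1+2\lambda)s(p)$, so its value is at least $s(x)(1+100\lambda^2)/(1+2\lambda)$. This is always at least $s(x)/2$, and it exceeds $3s(x)$ if $\lambda\ge\frac14$. Thus only competitors with $\lambda<\frac14$ matter, and they are smooth functions of $x$ with the required Hessian bound.
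\end{proof}

%------------------------------------------------------------------
\section{The area estimate}\label{sec:area}

Theorems \ref{thm:ricci} and \ref{thm:euler} will both follow from the next inequality, whose constant is purely dimensional.

\begin{theorem}\label{thm:area}
Let $3\le n\le6$, $\Ric\ge ng$ and $M\in\mathfrak{M}(N)$, and let $\varrho$ be admissible. Then, for every $0<t\le1$,
\begin{equation}\label{eq:area}
\h^n(M)\le C(n)\bigg(\frac{\Vol(N)}{t}+\ind(M)\,t^{n-2}+\int_{\{\varrho\le t\}}\varrho^{-3}+\int_{\{|\Rm|\ge t^{-2}\}}|\Rm|^{3/2}\bigg).
\end{equation}
\end{theorem}

\begin{proof}
Set $\tau=\eta\min\{\sigma,t/4\}$, and split $M$ into
\[
M_0=\{d<\tau\},\qquad M_1=\{d\ge\tau,\ \sigma<t/4\},\qquad M_2=\{d\ge\tau,\ \sigma\ge t/4\}.
\]
Let $G=|\Rm|^{3/2}$ on $\{|\Rm|\ge t^{-2}\}$ and $G=0$ elsewhere. We study the function
\[
u=\log\min\{d,\tau\}
\]
on $M$, which is continuous by Lemma \ref{lem:sheets}(b). An \emph{upper barrier} at $x$ is a smooth function near $x$ which is at least $u$ and equals $u$ at $x$.

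\medskip
\textbf{Claim 1:} If $x\in M_0$ and $\gamma$ is a geodesic realising $d(x)$, there is an upper barrier $\psi$ at $x$ with
\[
\Delta_M\psi(x)\le-n+C\int_\gamma G .
\]

\begin{proof}[Proof of Claim 1]
We work in the chart at $x$, and write $d=d(x)$ and $s=s(x)$. Parametrise $\gamma$ by arc length, from its foot point on a neighbouring graph $\Sigma$ to $x$. For $w\in T_xN$, let $W$ be the parallel field along $\gamma$ whose value at $x$ is the component of $w$ orthogonal to $\gamma'$.

In Fermi coordinates along $\gamma$, join each point near $x$ to $\Sigma$ by the coordinate line parallel to $\gamma$, and let $\phi$ be the length of this curve. Then $\phi$ is smooth and $\phi(x)=d(x)$. By Lemma \ref{lem:sheets}(b), $\psi=\log\phi$ is an upper barrier. The variation formulas for length give, at $x$,
\[
\nabla\phi=\gamma',\qquad \nabla^2\phi(w,w)=-\langle A_\Sigma(W,W),\gamma'(0)\rangle-\int_\gamma\Rm(W,\gamma',\gamma',W).
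\]
Since $\Sigma$ is minimal, $\Delta_N\phi=-\int_\gamma\Ric(\gamma',\gamma')\le-nd$.

Let $\nu$ be a unit normal to $M$ at $x$. Both $\nabla^M\phi$ and the component of $\nu$ orthogonal to $\gamma'$ have length $\theta$. Since $M$ is minimal, $\Delta_M\phi=\Delta_N\phi-\nabla^2\phi(\nu,\nu)$. Lemma \ref{lem:curv} therefore gives, for $\eta$ small,
\[
\Delta_M\psi\le-n+\theta^2\Big(\frac{C}{sd}+\frac1d\int_\gamma|\Rm|-\frac1{d^2}\Big)
\le-n+\frac{\theta^2}{d}\int_\gamma\Big(|\Rm|-\frac1{2d^2}\Big).
\]
By Lemma \ref{lem:sheets}(c), $\theta^2/d\le C/s$. Also $d<2\eta\min\{s,t\}$. So wherever the last integrand is positive, we have $|\Rm|\ge t^{-2}$ and $s^{-1}\le|\Rm|^{1/2}$. The claim follows.
\end{proof}

At points of $M_1$, Lemma \ref{lem:sigma} and minimality give an upper barrier with $\Delta_M\psi\le Cs^{-2}$. At points of $M_2$, the constant $\log(\eta t/4)$ is an upper barrier. The Hessians of all these barriers at their contact points are bounded above by a constant depending on $M$, $N$ and $\varrho$. Hence $u$ is semiconcave.

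It follows that $u$ is twice differentiable almost everywhere, and that the singular part of its distributional Laplacian is non-positive. The pointwise Laplacian thus has non-negative integral over the closed manifold $M$. It is bounded above by the Laplacian of any upper barrier, so
\begin{equation}\label{eq:balance}
n\,\h^n(M_0)\le\int_{M_0}(\Delta_Mu+n)_++C\int_{M_1}s^{-2}.
\end{equation}

\textbf{Claim 2:} $\displaystyle\int_{M_0}(\Delta_Mu+n)_+\le C\int_NG$.

\begin{proof}[Proof of Claim 2]
Let $Z$ be the subset of the unit normal bundle of $M$ formed by the initial vectors of all the geodesics in Claim 1. For $z\in Z$, denote the geodesic by $\gamma_z$, its length by $\ell(z)$ and its end point by $T(z)$. By Lemma \ref{lem:sheets}(c), $\ell$ is the time of first return to $M$, and this return is transverse. So $T$ is smooth near $Z$, and $T(Z)=M_0$.

Let $\mathcal J(z,r)$ be the Jacobian of the normal exponential map. The Jacobian of $T$ is
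\[
\mathcal J(z,\ell(z))/\sqrt{1-\theta^2}\le2\mathcal J(z,\ell(z)).
\]
In the chart, $\gamma_z$ minimises the distance to its initial sheet, so it has no interior focal point. As $M$ is minimal and $\Ric\ge0$, the function $\mathcal J(z,\cdot)$ is then non-increasing on $[0,\ell(z)]$. Claim 1 and the area formula give
\[
\int_{M_0}(\Delta_Mu+n)_+\le C\int_Z\int_0^{\ell(z)}G(\gamma_z(r))\,\mathcal J(z,r)\,dr\,dz .
\]

It remains to see that any $p\in N$ has at most two representations $p=\gamma_z(r)$ with $z\in Z$ and $0<r<\ell(z)$. Lift such a geodesic through the origin of the chart at $p$. By Lemma \ref{lem:sheets}, it joins the graphs immediately above and below the origin. It minimises the distance to the graph on which it starts, and continues to do so beyond the origin. For each of the two graphs, at most one geodesic has this property.
\end{proof}

\textbf{Claim 3:} $\displaystyle\int_{M_1}s^{-2}\le C\int_{\{s\le t\}}s^{-3}$ and $\h^n(M_2)\le C\Vol(N)/t$.

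\begin{proof}[Proof of Claim 3]
Put $M'=M_1\cup M_2$. If $\dist(x,p)<\tau(x)$ or $\dist(x,p)<7\tau(p)$, then $\tau(x)/\tau(p)\in[\frac15,5]$. In the chart at $p$, each point of $\Phi_p^{-1}(M')\cap\B_{6\tau(p)}$ therefore has distance at least $\tau(p)/5$ from the other graphs. A vertical line contains at most $C$ such points, so this set has area at most $C\tau(p)^n$.

Let $F\ge0$ on $M'$ and $F^*\ge0$ on $N$ satisfy $F(x)\le F^*(p)$ whenever $\dist(x,p)<\tau(x)$. We assert that
\begin{equation}\label{eq:fubini}
\int_{M'}\tau F\le C\int_NF^*.
\end{equation}
If the charts are injective, integrate $F(x)\tau(x)^{-n}$ over the pairs $(x,p)\in M'\times N$ with $\dist(x,p)<\tau(x)$. The fibre over $x$ has volume at least $c\tau(x)^{n+1}$, and the fibre over $p$ has area at most $C\tau(p)^n$. Fubini's theorem gives \eqref{eq:fubini}.

In general, replace the pairs by paths from $x$ to $p$ of length less than $\tau(x)$, and identify two paths if their lifts to a chart have the same end points. It does not matter whether we use the chart at $x$ or the chart at $p$, because the straight line homotopy in one chart lifts to the other. The classes form a space which the end point map identifies locally with an open subset of $M'\times N$. Its fibres are subsets of the charts and obey the same two bounds, so the same argument applies.

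For the first assertion of the claim, take $F=s^{-3}\mathbf 1_{M_1}$ and $F^*=8s^{-3}\mathbf 1_{\{s\le t\}}$. For the second, take $F=\mathbf 1_{M_2}$ and $F^*=1$.
\end{proof}

Since $s\le1$, we have $\h^n(M_1)\le\int_{M_1}s^{-2}$. Combining \eqref{eq:balance} with Claims 2 and 3, we obtain
\[
\h^n(M)\le C\Big(\frac{\Vol(N)}t+\int_{\{s\le t\}}s^{-3}+\int_NG\Big).
\]
Finally, take a maximal family of disjoint balls of radius $2r$ centred in $\{s_M\le r\}$. The hypersurface $M$ is unstable in each of them, so there are at most $\ind(M)$ balls. Their doubles cover $\{s_M\le r\}$, and Bishop's inequality gives $\Vol\{s_M\le r\}\le C\ind(M)r^{n+1}$. Summing over dyadic values of $r$ and using $n\ge3$, we get
\[
\int_{\{s\le t\}}s^{-3}\le\int_{\{\varrho\le t\}}\varrho^{-3}+8\int_{\{s_M\le2t\}}s_M^{-3}\le\int_{\{\varrho\le t\}}\varrho^{-3}+C\ind(M)\,t^{n-2}.
\]
This proves \eqref{eq:area}.
\end{proof}

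For later use, define the curvature radius
\[
r_N(p)=\sup\{r\le1\mid|\Rm|\le r^{-2}\text{ on }B_r(p)\}.
\]
It is $1$-Lipschitz. If $M$ is two-sided, then $\varrho=c(n)r_N$ is admissible: pull the metric back by $\exp_p$, and use the harmonic coordinates of Jost--Karcher \cite{JK82}.

%------------------------------------------------------------------
\section{The bubbling argument}\label{sec:bubbling}

In this section and the next, $N_k$ and $M_k$ are as in Theorem \ref{thm:bubbles}. Constants may depend on the sequence, but not on $k$. We pass to subsequences finitely many times without relabelling, and all statements are for large $k$. We write $\An(q;a,b)=\{a<\dist(\cdot,q)<b\}$.

We first collect the facts about the ambient manifolds. The $L^2$ bound in (i) is due to Cheeger--Naber \cite{CN15}. The rest of (i), and (ii), are due to Anderson \cite{And89} and Bando--Kasue--Nakajima \cite{BKN89}. Part (iii) is the curvature decay of Bando \cite[Proposition 3]{Ban90}, in the coordinates of Ozuch \cite[Section 6]{Ozu22}.

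\begin{prop}\label{prop:einstein}
There is $\eps_1>0$ with the following properties.
\begin{enumerate}
\item[(i)] We have $\int_{N_k}|\Rm|^2\le C$. If $r\le1$ and $\int_{B_r(p)}|\Rm|^2<\eps_1$, then $r_{N_k}(p)\ge cr$.
\item[(ii)] For $p_k\in N_k$ and $0<\lambda_k\le1$, a subsequence of $(N_k,\lambda_k^{-2}g_k,p_k)$ converges to an Einstein orbifold with finitely many isolated singular points. The limit is Ricci-flat if $\lambda_k\to0$. The convergence is smooth wherever $r_{N_k}/\lambda_k$ is locally bounded away from zero.
\item[(iii)] Suppose that $b_k\le1$, $a_k/b_k\to0$ and $\int_{\An(q_k;a_k,b_k)}|\Rm|^2<\eps_1$. Then, along a subsequence, there are $R_0\ge10$, $\beta\in(0,1]$, a finite group $\Gamma\subset SO(4)$ acting freely on $S^3$, and embeddings into $N_k$ of the annuli $\{R_0a_k\le r\le b_k/R_0\}$ of the flat cone $(\R^4/\Gamma,g_0)$, as follows. The image contains $\An(q_k;2R_0a_k,b_k/2R_0)$, the ratio $r/\dist(\cdot,q_k)$ lies in $[\frac12,2]$, and for every $j\ge0$
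\begin{equation}\label{eq:decay}
r^j|\nabla_{g_0}^j(g_k-g_0)|\le C_j\,\eps(r),\qquad\text{where }\ \eps(r)=\Big(\frac{a_k}r\Big)^\beta+\Big(\frac r{b_k}\Big)^\beta .
\end{equation}
\end{enumerate}
\end{prop}

Let $s_k$ be the function \eqref{eq:s} for $M_k$, with $\varrho=c\,r_{N_k}$. To treat curvature and index together, we put, for open $U\subset N_k$,
\[
E_k(U)=\eps_1^{-1}\int_U|\Rm|^2+\ind(M_k\cap U).
\]
This quantity is monotone in $U$ and superadditive on disjoint sets, and $E_k(N_k)\le E_0$ for some constant $E_0$. For $r\le1$,
\begin{equation}\label{eq:epsreg}
E_k(B_r(p))<1\quad\Longrightarrow\quad s_k(p)\ge cr .
\end{equation}

\textbf{Choosing the point-scale sequences.} We build a tree of sequences $(p_k,\lambda_k)$. Its root has $\lambda_k=1$ and arbitrary $p_k$.

Suppose that $(p_k,\lambda_k)$ has been chosen, and let $X$ be the associated limit orbifold. Let $\Y\subset X$ be the set of limits of points $x_k$ with $s_k(x_k)/\lambda_k\to0$. By \eqref{eq:epsreg}, we may assume that $\Y$ has at most $E_0$ points, and that $s_k/\lambda_k$ is locally bounded away from zero on $X\setminus\Y$. In particular $\Y$ contains all orbifold points.

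Choose $0<\delta<\frac14$ so that the closed balls of radius $2\delta$ about the points of $\Y$ are disjoint. For $y\in\Y$, let $q_k$ minimise $s_k$ on the part of $N_k$ corresponding to the ball about $y$. Then $q_k\to y$. After decreasing $\delta$, we may assume that, for each $\delta'\in(0,\delta)$ and all large $k$,
\[
E_k(\An(q_k;\delta'\lambda_k,\delta\lambda_k))<1 .
\]
Indeed, whenever this fails we pass to a subsequence and replace $\delta$ by $\delta'$, which can happen at most $E_0$ times.

Put $b_k=\delta\lambda_k$. Let $a_k$ be the smallest of the numbers $2^js_k(q_k)$, $j=0,1,\dots$, for which $E_k(\An(q_k;a_k,b_k))<1$. Then $a_k/b_k\to0$. We add $(q_k,a_k)$ to the tree as a child of $(p_k,\lambda_k)$, and call $\An(q_k;a_k,b_k)$ its \emph{neck}. By \eqref{eq:epsreg}, the set $\Y$ of the child lies in the closed unit ball about its base point.

\begin{lemma}
The tree is finite.
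\end{lemma}

\begin{proof}
Suppose that $(q_k,a_k)$ is not the root and has a child $(q_k',a_k')$, with outer radius $b_k'$. Since $q_k$ minimises $s_k$, we have $s_k(q_k)/a_k\to0$. Hence $E_k(\An(q_k;a_k/2,b_k))\ge1$. By \eqref{eq:epsreg}, also $E_k(B_{\kappa a_k}(q_k))\ge1$ for every fixed $\kappa>0$.

If $q_k'$ converges to the base point, then $B_{b_k'}(q_k')$ is disjoint from the first of these two sets. Otherwise it is disjoint from the second, for small $\kappa$. In both cases
\[
E_k(B_{b_k'}(q_k'))\le E_k(B_{b_k}(q_k))-1 .
\]
So the tree has bounded depth, and each vertex has at most $E_0$ children.
\end{proof}

On each neck, $M_k$ is stable and Proposition \ref{prop:einstein}(iii) applies. By \eqref{eq:epsreg}, Lemma \ref{lem:curv} and interior estimates,
\begin{equation}\label{eq:neckcurv}
r|A|+r^2|\nabla A|\le C\qquad\text{on }M_k\cap\{R_0a_k\le r\le b_k/R_0\}.
\end{equation}
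We enlarge $R_0$ so that, on this annulus,
\begin{equation}\label{eq:hess}
|\nabla^2(r^2/2)-g_k|+\big||\nabla r|^2-1\big|\le C\eps(r)\le\tfrac1{100}.
\end{equation}

\textbf{Area ratios.} The classical monotonicity formula is not available across the ambient bubbles. The next lemma replaces it. Let $\mu_k$ be the area measure of $M_k$.

\begin{lemma}\label{lem:ratio}
For each vertex $(q_k,a_k)$ other than the root, and $a_k\le\rho\le b_k$,
\begin{equation}\label{eq:ratio}
\mu_k(B_\rho(q_k))\le C(\rho/b_k)^3\mu_k(B_{b_k}(q_k)).
\end{equation}
Consequently $\mu_k(B_\rho(q_k))\le C\rho^3$ in the same range.
\end{lemma}

\begin{proof}
For $R_0a_k\le\rho\le b_k/R_0$, let $m(\rho)=\mu_k\{R_0a_k\le r\le\rho\}$. Integrate $\Delta_{M_k}(r^2/2)$ over this set. The inner boundary term is non-positive, so \eqref{eq:hess} and the coarea formula give, for almost every $\rho$,
\[
3\int_{\{R_0a_k\le r\le\rho\}}(1-C\eps(r))\,d\mu_k\le(1+C\eps(\rho))\,\rho\,m'(\rho).
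\]
This shows first that $m(\rho)/\rho^2$ is non-decreasing. Since $\beta\le1$, a dyadic summation then bounds the integral of $\eps(r)$ by $C\eps(\rho)m(\rho)$. Hence $\rho m'\ge(3-C\eps(\rho))m$. As $\int\eps(\rho)\,d\rho/\rho\le C$, we conclude that
\[
m(\rho)\le C(\rho/b_k)^3\mu_k(B_{b_k}(q_k)).
\]

Let $K_k$ be the compact region containing $q_k$ and bounded by $\{r=R_0a_k\}$. To prove \eqref{eq:ratio}, it remains to show that
\begin{equation}\label{eq:core}
\mu_k(K_k)\le C\,m(2R_0a_k).
\end{equation}
We argue by induction from the leaves, so we may assume \eqref{eq:ratio} for the children of $(q_k,a_k)$.

Suppose that \eqref{eq:core} fails. Rescale by $a_k^{-1}$, and multiply the varifold of $M_k$ by a constant so that $K_k$ has mass one. A subsequence converges, away from $\Y$, to a stationary varifold $V$ in the part of the Ricci-flat limit $X$ enclosed by $\{r=2R_0\}$. This varifold has no mass in $\{R_0<r<2R_0\}$.

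The outer balls of the children lie in $K_k$. By the induction hypothesis, no mass is lost at $\Y$, and $\|V\|(B_\kappa(y))\le C\kappa^3$ for $y\in\Y$. So $V\ne0$. Cutting off a vector field at distance $\kappa$ from $y$ changes the first variation by $O(\kappa^2)$. Hence the lift of $V$ to an orbifold chart at $y$ is stationary across $y$.

The hypersurface $S=\{r=3R_0/2\}$ is strictly convex. Let $x$ be a point of the support of $V$ nearest to $S$, and let $\gamma$ be a shortest geodesic from $S$ to $x$. Its interior contains no orbifold point. If $x$ is an orbifold point, we lift to the orbifold chart.

Take a piece of hypersurface $S'$ touching $S$ from outside at $\gamma(0)$, whose second fundamental form is positive definite and strictly smaller than that of $S$. Then $S'$ has no focal point on $\gamma$, the end point included. The distance $\phi$ from $S'$ along normal geodesics close to $\gamma$ is thus smooth near $x$. It satisfies $\phi\ge\dist(\cdot,S)$, with equality at $x$, and $\Delta\phi<0$ because $\Ric=0$.

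So near $x$ the support of $V$ lies in the strictly mean convex region $\{\phi\ge\phi(x)\}$, and touches its boundary. This contradicts the maximum principle for general stationary varifolds \cite[Theorem 1]{Whi10}, and proves \eqref{eq:core}.

The last statement of the lemma follows from \eqref{eq:ratio} and $\mu_k(N_k)\le\Lambda$, by induction from the root.
\end{proof}

%------------------------------------------------------------------
\section{The neck analysis}\label{sec:neck}

Fix a neck, and for $R\ge R_0$ put $\Nk_k(R)=\{Ra_k<r<b_k/R\}$. We show that $\Nk_k(R)$ carries neither total curvature nor topology when $R$ is large. For the curvature we use the method of Schoen--Simon--Yau \cite{SSY75} with the scale invariant exponent, as in B\'erard \cite{Ber91}.

\begin{lemma}\label{lem:neck}
We have
\[
\lim_{R\to\infty}\limsup_{k\to\infty}\bigg(\int_{M_k\cap\Nk_k(R)}|A|^3+\sup_{M_k\cap\Nk_k(R)}r|A|\bigg)=0 .
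\]
\end{lemma}

\begin{proof}
Put $F=\eps(r)^{1/2}/r$. By \eqref{eq:decay},
\[
|\Rm|+r|\nabla\Rm|\le CF^2,\qquad r|\nabla F|+r^2|\nabla^2F|\le CF,\qquad rF\le C .
\]
On a three-dimensional minimal hypersurface, the Simons and Kato inequalities \cite[Section 1]{SSY75} give
\begin{gather*}
\tfrac12\Delta|A|^2\ge|\nabla A|^2-|A|^4-C|\Rm||A|^2-C|\nabla\Rm||A|,\\
|\nabla A|^2\ge\tfrac85\big|\nabla|A|\big|^2-C|\Rm|^2 .
\end{gather*}
The function $f=(|A|^2+F^2)^{1/2}$ is smooth and positive, with $f\le C/r$ and $|\nabla f|\le|\nabla|A||+|\nabla F|$. Using \eqref{eq:neckcurv}, we obtain
\[
\tfrac12\Delta f^2\ge\tfrac32|\nabla f|^2-|A|^2f^2-CF^2/r^2 .
\]
Therefore $w=f^{1/2}$ satisfies
\[
w\Delta w=\tfrac12\Delta f-\frac{|\nabla f|^2}{4f}\ge-\tfrac12|A|^2f-CF/r^2 .
\]

Let $\varphi$ be a Lipschitz function with compact support in the neck. Stability, applied to $w\varphi$, gives
\[
\int\big(|A|^2+\Ric(\nu,\nu)\big)f\varphi^2\le\int\big(f|\nabla\varphi|^2-\varphi^2w\Delta w\big).
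\]
Since $|\Ric|f\le CF/r^2$, it follows that
\[
\tfrac12\int|A|^3\varphi^2\le C\int\frac{|\nabla\varphi|^2}{r}+C\int\frac{\eps(r)^{1/2}}{r^3}\,\varphi^2 .
\]
For $R>R_0^2$, choose $\varphi$ equal to one on $\Nk_k(R)$ and to zero outside $\Nk_k(\sqrt R)$, and affine in $\log r$ in between. By Lemma \ref{lem:ratio}, the area of $M_k$ in a dyadic annulus of radius $\rho$ is at most $C\rho^3$. Summing over these annuli gives
\[
\int_{M_k\cap\Nk_k(R)}|A|^3\le\frac C{\log R}+CR^{-\beta/4}.
\]

Finally, suppose that $r|A|\ge\kappa>0$ at a point of $M_k\cap\Nk_k(2R)$. By \eqref{eq:neckcurv}, an intrinsic ball about this point of radius $c\kappa r$ has total curvature at least $c\kappa^6$. So the supremum also tends to zero.
\end{proof}

The topological consequence is a Morse theory argument of the kind used in \cite{CKM17}.

\begin{lemma}\label{lem:top}
Let $R$ be sufficiently large, and suppose that $M_k$ is transverse to $\partial\Nk_k(R)$. Then, for large $k$, each component of $M_k\cap\overline{\Nk_k(R)}$ is diffeomorphic to a closed three-ball, to $S^2\times[0,1]$, or to $\R P^2\times[0,1]$.
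\end{lemma}

\begin{proof}
By \eqref{eq:hess} and Lemma \ref{lem:neck}, the intrinsic Hessian of $r^2/2$ on $M_k\cap\overline{\Nk_k(R)}$ is at least half the metric. All its critical points are therefore non-degenerate minima. So the set in question is a disjoint union of balls and of the product of its inner boundary with an interval.

The principal curvatures in $M_k$ of a regular level set of $r$ are at least $1/(4r)$. The sectional curvatures of $M_k$ are at least $-|\Rm|-|A|^2\ge-1/(100r^2)$. By the Gauss equation the level set has positive curvature, so its components are spheres or projective planes.
\end{proof}

%------------------------------------------------------------------
\section{Proofs of the results from the introduction}

\begin{proof}[Proof of Theorem \ref{thm:ricci}]
Let $r_h\le1$ be the harmonic radius, and let $T_r$ denote the $r$-neighbourhood of a set. Cheeger and Naber \cite[Section 1]{CN15} prove the following for each $q<2$. On a unit ball with bounded Ricci curvature and volume bounded below, $\int|\Rm|^q\le C$ and $\Vol(T_r\{r_h\le r\})\le Cr^{2q}$. By the theorems of Myers and Bishop--Gromov, we may cover $N$ by boundedly many such balls. So, with $C=C(n,K,v)$,
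\[
\int_N|\Rm|^{3/2}\le C,\qquad\Vol(T_r\{r_h\le r\})\le Cr^{7/2}.
\]

The Ricci bound gives $C^{1,1/2}$ estimates for the metric in harmonic coordinates. Hence there is an injective chart of radius $c\,r_h(p)$ at each $p$, where $c=c(n,K)\le1$. The function
\[
\varrho(p)=\inf_{p'\in N}\big(c\,r_h(p')+\dist(p,p')\big)
\]
is therefore admissible. Moreover $\{\varrho<r\}\subset T_r\{r_h<r/c\}$, so $\int_N\varrho^{-3}\le C$. Now apply Theorem \ref{thm:area} with $t=(1+\ind(M))^{-1/(n-1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
The Chern--Gauss--Bonnet formula reads $\int_N|\Rm|^2=32\pi^2\chi(N)$, so $\chi(N)\ge1$. We use the $\eps$-regularity theorem of Cheeger--Tian \cite{CT06}, which requires no volume bound: there are absolute constants $\eps_0,C_0$ such that, if $r\le1$ and $\int_{B_r(p)}|\Rm|^2\le\eps_0$, then $|\Rm|\le C_0r^{-2}$ on $B_{r/2}(p)$.

Hence there is an absolute constant $L$ such that $r_N(p)\le r\le1/L$ implies $\int_{B_{Lr}(p)}|\Rm|^2>\eps_0$. A disjoint family of such balls has at most $C\chi(N)$ members. Taking a maximal family and using Bishop's inequality, we get
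\[
\Vol\{r_N\le r\}\le C\chi(N)r^4 .
\]
For $r>1/L$ this is trivial. With $\varrho=c\,r_N$, both integrals in \eqref{eq:area} are therefore at most $C\chi(N)t$. Thus
\[
\h^3(M)\le C\Big(\frac{\Vol(N)}t+\big(\chi(N)+\ind(M)\big)t\Big),\qquad0<t\le1 .
\]
The result follows on choosing $t^2=\Vol(N)/\big(\Vol(S^4)(\chi(N)+\ind(M))\big)$, which is at most one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bubbles}]
Let $X_j$ and $\Y_j$ be the orbifolds and finite sets attached to the vertices of the tree in Section \ref{sec:bubbling}. On compact subsets of $X_j\setminus\Y_j$, the rescaled metrics converge smoothly. The rescaled hypersurfaces have bounded curvature there by Lemma \ref{lem:curv}, and bounded area by Lemma \ref{lem:ratio} or, at the root, by hypothesis. So they subconverge smoothly with finite multiplicity. The limits $\Sigma_j$ are embedded by the maximum principle. This proves Part 1.

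The regions $\Nk_k(R)$ of the different necks are disjoint. Removing them from $N_k$ leaves one compact piece for each vertex. After rescaling, these pieces converge to compact sets $X_j(R)\subset X_j\setminus\Y_j$, which exhaust $X_j\setminus\Y_j$ as $R\to\infty$. We may assume that the rescaled radial functions converge smoothly, and by Sard's theorem we may restrict to values of $R$ for which each $\Sigma_j$ is transverse to $\partial X_j(R)$. By scale invariance, the total curvature of $M_k$ in the $j$-th piece converges to $\A(\Sigma_j\cap X_j(R))$. Lemma \ref{lem:neck}, applied with one large $R$, shows that $\A(M_k)$ is bounded. Letting $R\to\infty$ gives Part 2.

Now fix such an $R$, large enough for Lemma \ref{lem:top}. The part of $M_k$ in the $j$-th piece is a covering of bounded degree of the compact manifold $\Sigma_j\cap X_j(R)$. There are finitely many such coverings. By Lemma \ref{lem:top}, $M_k$ is obtained from them by capping some boundary spheres with balls, and gluing the remaining boundary components in pairs. These components are spheres or projective planes, whose diffeomorphism groups have finitely many connected components \cite{EE69}. So only finitely many diffeomorphism types occur, and Part 3 holds along a subsequence.

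For Part 4, let $y$ be an orbifold point in the closure of $\Sigma_j$. Then $y\in\Y_j$, and its group is the group $\Gamma$ of the neck attached at $y$. Since $\dist(q_k,M_k)/b_k\to0$, we can choose $\rho_k$ with
\[
\rho_k/b_k\to0,\qquad\big(a_k+\dist(q_k,M_k)\big)/\rho_k\to0 .
\]
In the notation of Lemma \ref{lem:ratio}, inequality \eqref{eq:core} shows that $m(\rho_k)>0$. Hence $m(2\rho_k)\ge4m(\rho_k)>m(\rho_k)$, so $M_k$ meets $\{\rho_k\le r\le2\rho_k\}$.

Rescale by $\rho_k^{-1}$ and lift to $\R^4\setminus\{0\}$. By Lemmas \ref{lem:ratio} and \ref{lem:neck}, a subsequence converges to a non-empty, $\Gamma$-invariant, properly embedded, totally geodesic hypersurface. This is a union of parallel hyperplanes, with the origin removed. Thus $\Gamma$ permutes their two unit normals. Since $\Gamma$ acts freely on $S^3$, it has order at most two.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
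Myers' theorem bounds the diameter, and Theorem \ref{thm:ricci} bounds the area in terms of $v$ and $I$. So Theorem \ref{thm:bubbles} applies to every sequence of bounded index in this class. Part 2 excludes a sequence with $\A(M_k)\to\infty$, and Part 3 excludes a sequence of pairwise non-diffeomorphic hypersurfaces. In the last statement, a subsequence of bounded index would contradict Part 4. Indeed, the argument for Part 4 uses only that $\dist(q_k,M_k)/b_k\to0$.
\end{proof}

\end{document}
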